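\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\title{Dimension of the harmonic measure of arbitrary plane domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a formula for the Hausdorff dimension of the harmonic measure of any plane domain. It involves only the masses of the components of the sublevel sets of the Green function, and requires no dynamics, homogeneity or capacity density. It follows that this dimension is a conformal invariant. For uniformly perfect boundaries we also obtain the packing dimension and a geometric characterization of dimension one.
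\end{abstract}

\section{Introduction}

The aim of this paper is to determine the dimension of harmonic measure for every domain in the plane. Our starting point is the work of Batakis \cite{Ba2} on four-corner Cantor sets whose contraction ratio varies with the generation. Ergodic theory does not apply to these sets. He controls the dimension through their translation invariance, which reduces it to an entropy. We show that no invariance is needed: the dimension can always be read from the way the level sets of the Green function split. We first fix the notions of dimension.

\begin{Definition}
The lower and upper local dimensions of a measure $\mu$ at $x$ are
\[
\underline d(x)=\liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r},\qquad
\ov d(x)=\limsup_{r\to0}\frac{\log\mu(B(x,r))}{\log r}.
\]
The lower and upper Hausdorff dimensions $\dim_*\mu$ and $\dim^*\mu$ are the essential infimum and supremum of $\underline d$. They equal the infimum of the Hausdorff dimensions of the sets of positive, respectively full, measure. The packing dimensions are obtained in the same way from $\ov d$.
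\end{Definition}

Let $\Omega$ be a domain of the Riemann sphere whose complement $K$ has positive capacity. After a M\"obius transformation we may assume that $\infty\in\Omega$. Let $\omega$ be the harmonic measure at $\infty$ and let
\[
G(z)=\int\log|z-y|\,d\omega(y)-\log\capa K,\qquad z\in\C,
\]
be the Green function. For $t>0$ the set $\{G<t\}$ is open and has full measure. Denote by $U(t,x)$ its component containing $x$, and put
\[
m(t,x)=\omega\bigl(U(t,x)\bigr),\qquad L_k(x)=\int_{e^{-k}}^1\frac{dt}{m(t,x)} .
\]
When $G$ is continuous, its critical level lines cut $\{e^{-k}<G<1\}$ into annuli, and $L_k(x)$ is the sum of the moduli of those which surround $x$. We call $K$ uniformly perfect if $\capa(K\cap B(x,r))\ge cr$ for all $x\in K$ and $r\le\diam K$, with some $c>0$.

Makarov \cite{Mk1} proved that the dimension of $\omega$ is one if $K$ is connected. Jones and Wolff \cite{JW} proved that it never exceeds one; see also \cite{Wo}. Carleson \cite{Ca} showed, by counting critical points of $G$, that it is less than one for self-similar four-corner sets. This extends to uniformly perfect, uniformly disconnected sets \cite[Chapter IX]{GM}. Exact expressions in terms of critical points are known for polynomial Julia sets \cite{Mn,Pr} and for dynamically defined Cantor sets \cite{MV,Mk2}. Non-homogeneous Cantor sets are studied in \cite{Ba1,Ba2,BZ,BHa}. The examples of \cite{DJJ,CJT} show that the dimension need not be smaller than that of $K$, even for Ahlfors regular sets. In $\mathbb R^n$, the largest possible dimension has recently been characterized by a variational problem \cite{BJ}. We know of no earlier formula for the dimension in an individual plane domain of general type.

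\begin{Theorem}\label{main}
For every such domain $\Omega$ and for $\omega$-almost every $x$,
\begin{equation}\label{formula}
\underline d(x)=\Bigl(1+\limsup_{k\to\infty}\frac{L_k(x)}k\Bigr)^{-1},
\end{equation}
with the convention $1/\infty=0$. If $K$ is uniformly perfect, then also
\begin{equation}\label{packing}
\ov d(x)=\Bigl(1+\liminf_{k\to\infty}\frac{L_k(x)}k\Bigr)^{-1}\qquad\omega\mbox{-almost everywhere.}
\end{equation}
\end{Theorem}

Makarov's theorem is the case $m\equiv1$, and the Jones--Wolff theorem is the inequality $L_k\ge0$. Makarov's theorem can also be read as saying that every conformal image of the disc has harmonic measure of the same dimension. In this form it holds for all domains.

\begin{Corollary}\label{conformal}
If $\Omega$ and $\Omega'$ are conformally equivalent, their harmonic measures satisfy $\dim_*\omega=\dim_*\omega'$ and $\dim^*\omega=\dim^*\omega'$.
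\end{Corollary}

Call an integer $n\ge0$ a \emph{$\delta$-gap scale} at $x\in K$ if some Jordan curve in $B(x,2^{-n})$ surrounds $x$ and stays at distance at least $\delta2^{-n}$ from $K$.

\begin{Corollary}\label{gaps}
Let $K$ be uniformly perfect. For $\omega$-almost every $x$, we have $\underline d(x)=1$ if and only if, for every $\delta>0$, the $\delta$-gap scales at $x$ have density zero in $\mathbb N$.
\end{Corollary}

Theorem \ref{main} follows from a quantitative statement, valid for all domains.

\begin{Theorem}\label{quant}
Put $r_k(x)=e^{-k-L_k(x)}$ and $\varepsilon_k=A\sqrt{k\log k}$, where $A$ is a suitable absolute constant. For $\omega$-almost every $x$ and all large $k$,
\[
\omega\bigl(B(x,r_ke^{-\varepsilon_k})\bigr)\le2e^{-k},\qquad
\dist\bigl(x,\{G\ge e^{-k}\}\bigr)\le r_ke^{\varepsilon_k}.
\]
\end{Theorem}

\begin{Remark}
In the proof we replace $\omega$ by finitely many point masses and deform their potential with a parameter $s$, $\Re s>0$, which multiplies all levels by $\Re s$. As $\Re s\to0$ the critical levels merge, and Makarov's estimate for simply connected domains applies. After a correction by $e^{L\Re s}$, where $L$ is a sum of moduli as above, the distances between the masses are bounded \emph{above and below} uniformly in $s$. The maximum principle therefore carries estimates in both directions back to $s=1$.

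The deformation is the wringing of Branner and Hubbard \cite{BrH}, used here without dynamics. The idea of applying the maximum principle to such a family is due to Binder, Makarov and Smirnov \cite{BMS}, who bounded multifractal spectra of Julia sets in this way. See \cite{BS} for the extension of their bound announced by Binder and Jones. The tree of level sets, with lengths given by moduli, appears for polynomials in \cite{DM}.
\end{Remark}

\section{Notations and preliminary results}

We write $B(x,r)$ for open discs and $\ov B(x,r)$ for closed ones. The modulus of $\{1<|z|<e^h\}$ is $h$. The potential of a measure $\nu$ is $u(z)=\int\log|z-y|\,d\nu(y)$. We refer to \cite{Ra,GM} for standard facts on potentials and moduli.

\subsection{Potentials and their level sets}

Jensen's formula states that
\begin{equation}\label{jensen}
\frac1{2\pi}\int_0^{2\pi}u(z+re^{i\theta})\,d\theta=u(z)+\int_0^r\nu\bigl(\ov B(z,\rho)\bigr)\frac{d\rho}\rho .
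\end{equation}
The function $G$ is subharmonic and nonnegative. It vanishes on $K$ outside an $F_\sigma$ polar set, and $\omega$ does not charge polar sets. Put $M(x,r)=\max_{\ov B(x,r)}G$. If $G(x)=0$, then \eqref{jensen} and the Poisson formula give
\begin{equation}\label{J}
\omega\bigl(\ov B(x,r)\bigr)\le\frac{M(x,2r)}{\log2},\qquad
M(x,r)\le3\int_0^{2r}\omega\bigl(\ov B(x,\rho)\bigr)\frac{d\rho}\rho .
\end{equation}
If $K$ is uniformly perfect, $G$ is continuous and satisfies the usual H\"older estimate: there are $C,\alpha>0$, depending on $K$, such that
\begin{equation}\label{holder}
M(x,r)\le C(r/R)^\alpha M(x,R),\qquad x\in K,\quad 0<r<R\le\diam K.
\end{equation}
In that case split the integral in \eqref{J} at $\theta r$. The first part is at most $M(x,\theta r)$, which \eqref{holder} allows us to absorb when $\theta$ is small. Hence
\begin{equation}\label{reverse}
M(x,r)\le C\,\omega\bigl(B(x,2r)\bigr),\qquad x\in K,\quad r\le\diam K.
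\end{equation}

The next lemma takes care of irregular points for general $K$.

\begin{Lemma}\label{thin}
Let $E\subset\C$ be a continuum with more than one point and let $t\ge0$. If $G\le t$ on $E\cap\Omega$, then $G\le t$ on $E$.
\end{Lemma}
\begin{proof}
Suppose that $G(z)>t$ for some $z\in E$. Then $E\cap\{G\le t\}$ is thin at $z$. The rest of $E$ lies in an $F_\sigma$ polar set, so it is thin at $z$ too. But a continuum is not thin at any of its points \cite[\S3.8]{Ra}.
\end{proof}

A \emph{configuration} is a probability measure $\nu=\sum_jp_j\delta_{z_j}$, with finitely many distinct atoms and $p_j>0$, whose potential $u$ has a connected set $\{u\le0\}$. This set has capacity one. Let $U_j(t)$ be the component of $\{u<t\}$ containing $z_j$. It is a Jordan domain by the maximum principle. Let $\rho_j(t)$ be its conformal radius at $z_j$, and put
\[
m_j(t)=\nu\bigl(U_j(t)\bigr),\qquad\Lambda_j(t)=\int_t^0\frac{dt'}{m_j(t')}\quad(t\le0).
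\]
For $i\ne j$ put $t_{ij}=\inf\{t:z_j\in U_i(t)\}\le0$ and $\Lambda_{ij}=\Lambda_i(t_{ij})$.

\begin{Lemma}\label{rings}
Every configuration has the following properties.
\begin{enumerate}
\item[(a)] For $t_1<t_2$ the ring $U_j(t_2)\setminus\ov{U_j(t_1)}$ has modulus at least $\int_{t_1}^{t_2}dt/m_j(t)$.
\item[(b)] For $t\le0$ we have $\rho_j(t)\le\capa\ov{U_j(t)}\le e^{-\Lambda_j(t)}$.
\item[(c)] For $i\ne j$ the number $h_{ij}=\log|z_i-z_j|+\Lambda_{ij}$ satisfies $-p_j^{-1}\log4\le h_{ij}\le\log4$.
\end{enumerate}
\end{Lemma}
\begin{proof}
If $[t_1,t_2]$ contains no critical value of $u$, then $m_j$ is constant on it. The function $\exp((u+iu^*)/m_j)$, where $u^*$ is the harmonic conjugate, maps the ring conformally onto a round annulus of modulus $(t_2-t_1)/m_j$. There are finitely many critical values, so (a) follows from the superadditivity of the modulus.

Superadditivity inside a large disc also shows that the capacities of the two boundary curves of a ring of modulus $h$ have ratio at least $e^h$. Since $\capa\{u\le0\}=1$, this gives the second inequality in (b). The first holds because the area of a Jordan domain lies between $\pi\rho^2$ and $\pi\capa^2$, where $\rho$ is any conformal radius.

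The diameter of a continuum is at most four times its capacity, so (b) gives $h_{ij}\le\log4$. Now fix $i$ and take $\ell<\min_{j\ne i}t_{ij}$. Then $(\ell-u)/p_i$ is the Green function of $U_i(\ell)$ with pole $z_i$. Therefore
\[
\sum_{j\ne i}p_j\log|z_i-z_j|=\ell-p_i\log\rho_i(\ell)\ge\ell+p_i\Lambda_i(\ell).
\]
On the other hand,
\[
\sum_{j\ne i}p_j\Lambda_{ij}=\int_\ell^0\frac{m_i(t)-p_i}{m_i(t)}\,dt=-\ell-p_i\Lambda_i(\ell).
\]
Thus $\sum_{j\ne i}p_jh_{ij}\ge0$. Together with the upper bounds, this gives $p_jh_{ij}\ge-\log4$.
\end{proof}

If $G$ is continuous, the same proof gives (a) for the domains $U(t,x)$, $t>0$.

\subsection{Estimates near a connected level set}

The following lemma is a form of Makarov's estimate for simply connected domains. From here to the end of Section 3, the constants $C,c$ are absolute unless otherwise indicated.

\begin{Lemma}\label{makarov}
Let $\nu$ be a configuration and $0<r\le8$. Let $\mathcal B$ be a family of closed discs of radius $r$, centered at atoms of $\nu$, with centers at mutual distance at least $r/64$. Suppose that each $B\in\mathcal B$ contains a point where $u\ge-\nu(B)/2$. Then
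\[
\sum_{B\in\mathcal B}\nu(B)^{1+\tau}\le C\tau^{-2}r^{\tau-80\tau^2},\qquad0<|\tau|\le\tfrac1{100}.
\]
\end{Lemma}
\begin{proof}
Put $X=\{u\le0\}$ and $D(z)=\dist(z,X)$. Let $\psi(\zeta)=\zeta+O(1)$ map $\{|\zeta|>1\}$ conformally onto $\C\setminus X$, so that $u(\psi(\zeta))=\log|\zeta|$. The function $b(z)=\log\psi'(1/z)$ vanishes at $0$, and $(1-|z|^2)|b'(z)|\le6$ by Goluzin's distortion theorem \cite{Go}.

By Makarov's inequality \cite[Theorem 8.9]{Po}, the mean of $|b|^{2n}$ on $|z|=e^{-g}$ is at most $n!\,V^n$, where $V=-36\log(1-e^{-2g})$. So the mean of $\exp(|b|^2/2V)$ is at most $2$. Since $|\beta b|\le|b|^2/2V+\beta^2V/2$, we get
\[
\int_0^{2\pi}|\psi'(e^{g+i\theta})|^\beta\,d\theta\le Cg^{-18\beta^2},\qquad0<g<5,\quad|\beta|\le1 .
\]
Take $\beta=-\tau+80\tau^2$, so that $\tau+\beta-18\beta^2\ge20\tau^2$. By Koebe's theorem, $D(\psi(e^{g+i\theta}))$ is comparable to $g|\psi'(e^{g+i\theta})|$ for $0<g<5$. Changing variables,
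\begin{equation}\label{area}
\int_{\{0<u<5\}}u^{1+\tau}D^{\beta-2}\,dA\le C\int_0^5g^{\tau+\beta-18\beta^2-1}\,dg\le C\tau^{-2}.
\end{equation}

Let $B=\ov B(x,r)\in\mathcal B$, and let $z_0\in B$ satisfy $u(z_0)\ge-\nu(B)/2$. By \eqref{jensen}, the mean of $u$ on the circle $|z-z_0|=6r$ is at least $(\log3-\frac12)\nu(B)\ge\nu(B)/2$. By the maximum principle, each circle $|z-x|=\rho$ with $7r\le\rho\le14r$ contains a point $w$ with $u(w)\ge\nu(B)/2$.

We have $D(w)\le\rho$. On $B(w,D(w)/2)$, the function $D$ is comparable to $D(w)$, and $u\ge\nu(B)/6$ by Harnack's inequality. As $\beta<1$, the integral of $u^{1+\tau}D^{\beta-2}$ over the part of this circle outside $X$ is at least
\[
c\,\nu(B)^{1+\tau}D(w)^{\beta-1}\ge c'\,\nu(B)^{1+\tau}r^{\beta-1}.
\]
Integrating in $\rho$ gives
\[
\nu(B)^{1+\tau}r^\beta\le C\int_{B(x,14r)\setminus X}u^{1+\tau}D^{\beta-2}\,dA .
\]
The discs $B(x,14r)$ have bounded overlap, and $u<5$ on them because $\diam X\le4$. We sum over $\mathcal B$ and apply \eqref{area}.
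\end{proof}

\subsection{Deforming a configuration}

\begin{Lemma}\label{wring}
Let $\nu$ be a configuration and $\ell<0$. For every $s\in\C$ with $\sigma=\Re s>0$ there is a homeomorphism $\Phi_s$ of $\C$, conformal on $\{u<\ell\}$, such that $\Phi_1$ is the identity and:
\begin{enumerate}
\item[(a)] the potential $u_s$ of $\nu_s=\sum_jp_j\delta_{\Phi_s(z_j)}$ satisfies $u_s\circ\Phi_s=u+(\sigma-1)\max(u,\ell)$;
\item[(b)] the functions $\log|\Phi_s(z_i)-\Phi_s(z_j)|$, $i\ne j$, and $\log|\Phi_s'(z_j)|$ are harmonic in $s$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $\mu_s=\frac{s-1}{s+1}\,u_{\bar z}/u_z$ on $\{u>\ell\}$ and $\mu_s=0$ elsewhere. Let $\varphi_s$ be the quasiconformal map with Beltrami coefficient $\mu_s$ that fixes $0$, $1$ and $\infty$. By the Ahlfors--Bers theorem \cite{AB}, $\varphi_s(z)$ is jointly continuous and is holomorphic in $s$. By Cauchy's formula, $\varphi_s'(z_j)$ is holomorphic in $s$ as well.

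Away from the atoms write locally $f=u+iu^*$ and $F=f+(s-1)\max(u,\ell)$. The function $F$ is locally Lipschitz. It equals $\frac{s+1}2f+\frac{s-1}2\bar f$ where $u>\ell$, and $f$ plus a constant where $u<\ell$. Thus $F_{\bar z}=\mu_sF_z$ almost everywhere, and $F\circ\varphi_s^{-1}$ is holomorphic. Its real part
\[
v=\bigl(u+(\sigma-1)\max(u,\ell)\bigr)\circ\varphi_s^{-1}
\]
is therefore harmonic off the points $\varphi_s(z_j)$.

Since $\varphi_s$ is conformal near $z_j$, we have $v=p_j\log|z-\varphi_s(z_j)|+O(1)$ near $\varphi_s(z_j)$. Also $v\to+\infty$ at infinity. By Liouville's theorem,
\[
v(z)=\sum_jp_j\log|z-\varphi_s(z_j)|+c(s)
\]
for a real constant $c(s)$. Evaluating at $\varphi_s(z_*)$, for a fixed $z_*$ with $u(z_*)>\ell$, shows that $c(s)$ is harmonic in $s$. Clearly $c(1)=0$. The maps $\Phi_s=e^{c(s)}\varphi_s$ have the required properties.
\end{proof}

By (a), $\nu_s$ is again a configuration. Marking the quantities attached to it by a superscript $s$, we have
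\begin{equation}\label{scaling}
U_j^s(\sigma t)=\Phi_s\bigl(U_j(t)\bigr),\qquad\Lambda_j^s(\sigma t)=\sigma\Lambda_j(t),\qquad\ell\le t\le0 .
\end{equation}

\section{Proof of the main result}

We first prove two inequalities for configurations, with constants independent of the number of atoms. We use the Phragm\'en--Lindel\"of principle in the following form. If $\Psi$ is subharmonic and bounded on $\{\Re s>0\}$, and $\Psi(s)\le M$ whenever $\Re s$ is small enough, then $\Psi(1)\le M$.

\begin{Proposition}\label{finite}
Let $\nu$ be a configuration and $0<\tau\le1/100$.
\begin{enumerate}
\item[(i)] Put $a=1-81\tau$ and $I_i=\sum_{j\ne i}p_j\bigl(|z_i-z_j|e^{\Lambda_{ij}}\bigr)^{-a}$. Then
\[
\sum_ip_iI_i^\tau\le C\tau^{-4}.
\]
\item[(ii)] Let $\ell<0$, $0<\gamma\le1$ and $R_j=\dist(z_j,\{u\ge\ell\})$. Let $J$ be the set of indices with $\nu(B(z_j,R_j/2))\le\gamma$. Then
\[
\sum_{j\in J}p_j\bigl(R_je^{\Lambda_j(\ell)}\bigr)^\tau\le C\tau^{-4}\gamma^{\tau-80\tau^2}.
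\]
\end{enumerate}
\end{Proposition}

\begin{proof}
(i) We may assume that there are at least two atoms. Apply Lemma \ref{wring} with $\ell<\min t_{ij}$, and write $w_j=\Phi_s(z_j)$. By \eqref{scaling},
\[
h_{ij}^s=\log|w_i-w_j|+\sigma\Lambda_{ij}.
\]
This is harmonic in $s$. It is bounded, by Lemma \ref{rings}(c) applied to $\nu_s$. The logarithm of a sum of exponentials of harmonic functions is subharmonic, so
\[
\Psi(s)=\sum_ip_i\Bigl(\sum_{j\ne i}p_je^{-ah^s_{ij}}\Bigr)^\tau
\]
is subharmonic and bounded. We must estimate $\Psi(1)$, and it is enough to estimate $\Psi(s)$ when $\sigma|\ell|\le\frac12\min p_j$.

Since $\Lambda_{ij}\ge0$, $|w_i-w_j|\le4$ and $\tau\le1$, we have
\begin{equation}\label{dyadic}
\Psi(s)\le\sum_{r}(r/2)^{-a\tau}\sum_ip_i\,\nu_s\bigl(\ov B(w_i,r)\setminus\{w_i\}\bigr)^\tau,
\end{equation}
where $r$ runs over $4,2,1,\frac12,\dots$ Fix $r$. Among the points $w_i$ which contribute to the inner sum, choose a maximal $r$-separated set. Let $\mathcal B$ consist of the closed discs of radius $2r$ centered at the chosen points. Each contributing disc $\ov B(w_i,r)$ lies in some $B\in\mathcal B$, so the inner sum is at most $\sum_{\mathcal B}\nu_s(B)^{1+\tau}$.

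Each $B\in\mathcal B$ contains two atoms, and these lie in different components of $\{u_s<\sigma\ell\}$. The segment joining them therefore contains a point where $u_s\ge\sigma\ell\ge-\nu_s(B)/2$. Lemma \ref{makarov} bounds the inner sum by $C\tau^{-2}r^{\tau-80\tau^2}$. Now \eqref{dyadic} gives
\[
\Psi(s)\le C\tau^{-2}\sum_rr^{\tau^2}\le C\tau^{-4}.
\]

(ii) Apply Lemma \ref{wring} with the given $\ell$, and again write $w_j=\Phi_s(z_j)$. The conformal radius of $\Phi_s(U_j(\ell))$ at $w_j$ is $\varrho_j=\rho_j(\ell)|\Phi_s'(z_j)|$. The function
\[
\Psi(s)=\sum_{j\in J}p_j\bigl(\varrho_je^{\sigma\Lambda_j(\ell)}\bigr)^\tau
\]
is subharmonic. It is at most $1$, by Lemma \ref{rings}(b) and \eqref{scaling}. As $R_j\le\rho_j(\ell)$, it suffices to estimate $\Psi(1)$. So let $\sigma$ be small enough that $\sigma|\ell|\le\frac12\min p_j$ and $\sigma\Lambda_j(\ell)\le1$ for all $j$.

Put $S_j=\dist(w_j,\{u_s\ge\sigma\ell\})$. By Koebe's theorem, $\varrho_j/4\le S_j\le\varrho_j\le1$. Moreover $\Phi_s(B(z_j,R_j/2))$ contains the disc about $w_j$ of radius $|\Phi_s'(z_j)|R_j/8\ge S_j/32$. Hence
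\[
\nu_s\bigl(B(w_j,S_j/32)\bigr)\le\gamma,\qquad j\in J.
\]
For $r=1,\frac12,\dots$ let $J_r=\{j\in J:r/2<S_j\le r\}$. Choose a maximal $r/64$-separated subset of $\{w_j:j\in J_r\}$, and let $\mathcal B$ consist of the closed discs of radius $r$ centered at its points. Each of them contains a point where $u_s\ge\sigma\ell$. The concentric open discs of radius $r/64$ cover $\{w_j:j\in J_r\}$ and have mass at most $\gamma$. Lemma \ref{makarov}, with $-\tau$ in place of $\tau$, gives
\[
\sum_{j\in J_r}p_j\le\sum_{\mathcal B}\min\bigl(\gamma,\nu_s(B)\bigr)\le\gamma^\tau\sum_{\mathcal B}\nu_s(B)^{1-\tau}\le C\tau^{-2}\gamma^\tau r^{-\tau-80\tau^2}.
\]
Treating separately the indices with $S_j\le\gamma$, we obtain
\[
\Psi(s)\le C\sum_{j\in J}p_jS_j^\tau\le C\gamma^\tau+C\tau^{-2}\gamma^\tau\sum_{\gamma<r\le1}r^{-80\tau^2}\le C\tau^{-4}\gamma^{\tau-80\tau^2}.\qedhere
\]
\end{proof}

We now approximate $\omega$ by configurations. A dilation of $K$ leaves $L_k$ unchanged and multiplies all radii by a constant, which is absorbed by increasing $A$ in Theorem \ref{quant}. We therefore assume that $K\subset B(0,1/4)$, and we put $g_0=-\log\capa K>1$.

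Let $\nu_n$ be obtained by moving the $\omega$-mass of each half-open dyadic square of side $2^{-n}$ to its center. Let $u_n$ be its potential and put $G_n=u_n+g_0$. Then $\nu_n\to\omega$ weakly, and $G_n\to G$ locally uniformly on $\C\setminus K$. For large $n$ the atoms lie in $B(0,1/3)$, where $u_n<0$. Every component of $\{u_n\le0\}$ contains an atom, by the minimum principle. So $\nu_n$ is a configuration.

Let $K_0$ be the set of $x\in\supp\omega$ such that $G(x)=0$ and all dyadic squares containing $x$ have positive mass. It has full measure. For $x\in K_0$, let $x_n$ be the center of the square of side $2^{-n}$ containing $x$. Let $m^{(n)}(t,x)$ be the $\nu_n$-mass of the component of $\{G_n<t\}$ containing $x_n$. For $0<g<g_0$ put
\begin{align*}
\Lambda(g,x)&=\int_g^{g_0}\frac{dt}{m(t,x)},&R(g,x)&=\dist(x,\{G\ge g\}),\\
\Lambda^{(n)}(g,x)&=\int_g^{g_0}\frac{dt}{m^{(n)}(t,x)},&R^{(n)}(g,x)&=\dist(x_n,\{G_n\ge g\}).
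\end{align*}
The second line is also defined for $g\le0$. It gives the quantities $\Lambda_j(\ell)$ and $R_j$ of the configuration $\nu_n$ for $z_j=x_n$ and $\ell=g-g_0$.

\begin{Lemma}\label{limit}
(a) For $x\in K_0$ and $0<g<g_0$, we have $\Lambda^{(n)}(g,x)\to\Lambda(g,x)$ and $R^{(n)}(g,x)\to R(g,x)$.

(b) There are numbers $\eta_n\to0$ such that $m^{(n)}(t,x)\le\eta_n$ whenever $t\le-\eta_n$ and $x\in K_0$.
\end{Lemma}

\begin{proof}
(a) The kernel $\log|z-y|$ is upper semicontinuous, so
\begin{equation}\label{hartogs}
\limsup_n\max_FG_n\le\max_FG\qquad\mbox{for every compact }F\subset\C.
\end{equation}
Fix $t>0$. Apply \eqref{hartogs} to connected compact neighborhoods of $x$ which exhaust $U(t,x)$. This gives $\liminf m^{(n)}(t,x)\ge m(t,x)$.

For the opposite bound, let $E_n$ be the closure of the component of $\{G_n<t\}$ containing $x_n$. Pass to a subsequence along which $m^{(n)}(t,x)$ tends to its upper limit and $E_n$ converges in the Hausdorff metric. The limit $E$ is compact and connected, contains $x$, and satisfies $G\le t$ on $E\cap\Omega$. Either $E=\{x\}$ or Lemma \ref{thin} applies. In both cases $E\subset U(t',x)$ for every $t'>t$. Hence
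\[
\limsup m^{(n)}(t,x)\le\omega(E)\le m(t',x).
\]
Thus $m^{(n)}(t,x)\to m(t,x)$ at each continuity point of the monotone function $m(\cdot,x)$. For large $n$ and $t\ge g$ we have $m^{(n)}(t,x)\ge m(g,x)/2>0$. So $\Lambda^{(n)}\to\Lambda$ by dominated convergence.

Applying \eqref{hartogs} to discs gives $\liminf R^{(n)}\ge R$. Let $\rho>R$. As $G(x)=0$, the maximum principle shows that $G$ exceeds $g$ somewhere in $B(x,\rho)$. By the submean inequality it does so on a set of positive area, hence at some point $z\in\Omega$. Since $G_n(z)\to G(z)$, we get $\limsup R^{(n)}\le\rho$.

(b) Put $\delta=2^{-n}$, and let $z$ lie on a line of the dyadic grid of side $\delta$. For $y\in K_0$ we have $|z-y_n|\ge\delta/2$ and $|y-y_n|\le\delta$. So $|z-y_n|\ge|z-y|/3$ always, and $|z-y_n|\ge(1-\sqrt\delta)|z-y|$ if $|z-y|\ge\sqrt\delta$. Therefore $G_n(z)\ge G(z)-\eta_n\ge-\eta_n$, where
\[
\eta_n=(\log3)\sup_{w\in\C}\omega\bigl(B(w,\sqrt\delta)\bigr)-\log(1-\sqrt\delta).
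\]
These numbers tend to $0$ because $\omega$ has no atoms. For $t\le-\eta_n$, each component of $\{G_n<t\}$ lies in a single square, and the mass of a square is at most $\eta_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quant}]
Fix $0<g\le1/2$ and $0<\tau\le1/100$, and let $a=1-81\tau$. Let $I^{(n)}(x)$ be the number $I_i$ of Proposition \ref{finite}(i) for the atom $x_n$ of $\nu_n$. Put $I_\tau=\liminf_nI^{(n)}$. By Fatou's lemma,
\begin{equation}\label{moment1}
\int I_\tau^{\,\tau}\,d\omega\le C\tau^{-4}.
\end{equation}
For $x\in K_0$, choose $t<g$ with $\Lambda^{(n)}(t,x)=\Lambda^{(n)}(g,x)+1$. Monotonicity of $m^{(n)}$ gives $m^{(n)}(t,x)\le g-t$. Using this bound if $t>-\eta_n$, and Lemma \ref{limit}(b) otherwise, we get $m^{(n)}(t,x)\le g+\eta_n$.

If $z_i=x_n$ and an atom $z_j$ lies outside the component of $\{G_n<t\}$ containing $x_n$, then $\Lambda_{ij}\le\Lambda^{(n)}(g,x)+1$. Hence, for every $r>0$,
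\[
\nu_n\bigl(B(x_n,r)\bigr)\le g+\eta_n+\bigl(re^{\Lambda^{(n)}(g,x)+1}\bigr)^aI^{(n)}(x).
\]
Taking lower limits and using Lemma \ref{limit}(a),
\begin{equation}\label{ball}
\omega\bigl(B(x,r)\bigr)\le g+\bigl(re^{\Lambda(g,x)+1}\bigr)^aI_\tau(x).
\end{equation}

Next, $G<g$ on $B(x,R(g,x))$, so \eqref{jensen} gives $\omega(\ov B(x,R(g,x)/2))\le g/\log2<2g$. By Lemma \ref{limit}(a) and weak convergence, $\nu_n(B(x_n,R^{(n)}(g,x)/2))\le2g$ for large $n$. Proposition \ref{finite}(ii) with $\gamma=2g$ and Fatou's lemma yield
\begin{equation}\label{moment2}
\int\bigl(R(g,x)e^{\Lambda(g,x)}\bigr)^\tau\,d\omega(x)\le C\tau^{-4}g^{\tau-80\tau^2}.
\end{equation}

For large $k$ put $\kappa=\sqrt{k\log k}$, $\tau=\kappa/k$ and $g=e^{-k}$. Then $\tau\kappa=\tau^2k=\log k$. By \eqref{moment1}, \eqref{moment2} and Chebyshev's inequality,
\[
\omega\{I_\tau>e^{4\kappa}\}\le Ck^{-2},\qquad
\omega\bigl\{R(g,\cdot)e^{\Lambda(g,\cdot)}>ge^{100\kappa}\bigr\}\le Ck^{-18}.
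\]
By the Borel--Cantelli lemma, almost every $x$ avoids both sets for all large $k$. The difference $\Lambda(e^{-k},x)-L_k(x)$ is nonnegative and independent of $k$. So $R(e^{-k},x)\le r_ke^{100\kappa}$, which is the second assertion.

For the first assertion take $r=r_ke^{-100\kappa}$ in \eqref{ball}. Up to a constant depending on $x$, the last term is at most
\[
\exp\bigl(-(1-81\tau)(k+100\kappa)+4\kappa\bigr)=\exp(-k-15\kappa+8100\log k),
\]
which is $o(e^{-k})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $x$ be a point with $G(x)=0$ at which Theorem \ref{quant} holds. Let $\lambda^*$ and $\lambda_*$ be the upper and lower limits of $L_k(x)/k$. The radii $r_k'=r_ke^{-\varepsilon_k}$ decrease to $0$. For $r'_{k+1}<r\le r_k'$ we have
\[
\frac{\log\omega(B(x,r))}{\log r}\ge\frac{k-\log2}{k+1+L_{k+1}+\varepsilon_{k+1}} .
\]
Hence $\underline d(x)\ge(1+\lambda^*)^{-1}$. Taking $r=r_k'$ gives in the same way $\ov d(x)\ge(1+\lambda_*)^{-1}$.

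Suppose that $0<d<\underline d(x)$. By \eqref{J}, $M(x,r)=O(r^d)$ as $r\to0$. Theorem \ref{quant} gives $M(x,r_ke^{\varepsilon_k})\ge e^{-k}$. Thus $k\ge d(k+L_k-\varepsilon_k)-O(1)$, and so $d\le(1+\lambda^*)^{-1}$. This proves \eqref{formula}.

If $K$ is uniformly perfect, \eqref{reverse} gives $\omega(B(x,2r_ke^{\varepsilon_k}))\ge ce^{-k}$ for large $k$, with $c$ depending on $K$. For small $r$, let $k$ be the largest index with $2r_ke^{\varepsilon_k}>r$. Then $\omega(B(x,r))\ge ce^{-k-1}$ and $\log(1/r)\ge k+L_k-\varepsilon_k-\log2$. Hence $\ov d(x)\le(1+\lambda_*)^{-1}$, which proves \eqref{packing}.
\end{proof}

\section{Consequences and remarks}

\begin{proof}[Proof of Corollary \ref{conformal}]
The dimensions do not depend on the pole and are M\"obius invariant. So we may assume that the conformal map $f:\Omega\to\Omega'$ fixes $\infty$. Then $G'\circ f=G$, where $G'$ is the Green function of $\Omega'$.

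Like any homeomorphism of domains, $f$ induces a homeomorphism $f_*$ between the spaces of complementary components. A component $E$ lies inside a Jordan curve $\Gamma\subset\Omega\cap\C$ if and only if $f_*E$ lies inside $f(\Gamma)$. For smooth $\Gamma$, the harmonic measure of the inside of $\Gamma$ is the flux of $G$ through $\Gamma$ divided by $2\pi$. This is preserved by $f$. Every open and closed set of components is cut out by finitely many such curves with disjoint interiors. Hence $f_*$ preserves the measures induced by $\omega$ and $\omega'$.

For $t>0$ put $\Omega_t=\{z\in\Omega:G(z)>t\}$, which is connected by the extended maximum principle. Let $\tilde m(t,x)$ be the infimum of the harmonic measure of the inside of $\Gamma$, over smooth Jordan curves $\Gamma\subset\Omega_t\cap\C$ surrounding $x$. This depends only on the component of $K$ containing $x$, and it is preserved by $f_*$.

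Let $G(x)=0$. Each such curve encloses $U(t,x)$, so $m(t,x)\le\tilde m(t,x)$. Moreover $\tilde m(t,x)=\omega(E)$, where $E$ is the component of $\C\setminus\Omega_t$ containing $x$. By Lemma \ref{thin}, $E\subset U(t',x)$ for every $t'>t$. Thus $m(t,x)=\tilde m(t,x)$ for all but countably many $t$, and the functions $L_k$ are preserved by $f_*$. By \eqref{formula}, $\underline d$ has the same distribution for $\omega$ and for $\omega'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gaps}]
By Theorem \ref{main} it suffices to show, for almost every $x$, that $\lambda=\limsup L_k(x)/k$ is positive if and only if the $\delta$-gap scales have positive upper density for some $\delta$. Constants may now depend on $K$, $x$ and the parameters $\eta,\delta$ below.

Suppose that $\lambda>0$. Put $V_k=U(e^{-k},x)$, $D_k=\diam V_k$ and $R_k=\dist(x,\partial V_k)$. Since $M(x,R_k)=e^{-k}$, estimate \eqref{holder} gives $R_{k+1}\ge cR_k$ for large $k$.

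By Lemma \ref{rings}(a) for $G$, the ring $V_k\setminus\ov{V_{k+1}}$ has modulus at least $\Delta_k=L_{k+1}-L_k$. By Teichm\"uller's modulus theorem,
\[
\dist(V_{k+1},\partial V_k)\ge\phi(\Delta_k)D_{k+1},
\]
where $\phi$ is a positive increasing function tending to infinity. As the left side is at most $R_k\le CD_{k+1}$, the numbers $\Delta_k$ are bounded. So for some $\eta>0$ the set $S=\{k:\Delta_k\ge\eta\}$ has positive upper density.

For $k\in S$, the domain $V_k$ contains the $cD_{k+1}$-neighborhood of $V_{k+1}$. In particular $D_k\ge(1+c)D_{k+1}$. We have $G<e^{-k}$ on this neighborhood and $G=e^{-k-1}$ on $\partial V_{k+1}$. Applying \eqref{holder} at the point of $K$ nearest to $\partial V_{k+1}$ gives $\dist(\partial V_{k+1},K)\ge c'D_{k+1}$. Hence the integer $n(k)$ defined by $2^{-n(k)-1}\le D_{k+1}<2^{-n(k)}$ is a $(c'/2)$-gap scale for large $k\in S$. The map $k\mapsto n(k)$ has bounded multiplicity on $S$, and $n(k)\le Ck$ because $D_{k+1}\ge R_{k+1}$. So the gap scales have positive upper density.

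Conversely, suppose that the $\delta$-gap scales have positive upper density. For such a scale $n$, let $\Gamma_n$ be a corresponding curve and put $\gamma_n=\min_{\Gamma_n}G$. By Harnack's inequality and the maximum principle, $G\le C\gamma_n$ on and inside $\Gamma_n$. The part of $K$ inside $\Gamma_n$ is covered by boundedly many discs of radius $\delta2^{-n-2}$ centered on it. By \eqref{J} it has measure at most $C\gamma_n$. For $t\le\gamma_n$ the set $U(t,x)$ lies inside $\Gamma_n$, and therefore
\[
\int_{\gamma_n/2}^{\gamma_n}\frac{dt}{m(t,x)}\ge c .
\]
We have $cM(x,\delta2^{-n-1})\le\gamma_n\le M(x,2^{-n})$. By \eqref{holder} there is an integer $p$ such that $\gamma_{n'}\le\gamma_n/2$ for all large gap scales with $n'\ge n+p$. Finally, at almost every point we have $\omega(B(x,r))\ge r^3$ for small $r$, as for any finite measure in the plane. With \eqref{J} this gives $\gamma_n\ge e^{-3n+1}$ for large $n$. Hence $L_{3n}(x)$ is at least a constant multiple of the number of gap scales up to $n$, minus a constant. So $\lambda>0$.
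\end{proof}

For the four-corner sets of \cite{Ba2}, every large $n$ is a $\delta$-gap scale for a fixed $\delta$, and we recover $\underline d<1$ almost everywhere. For the disconnected Julia set of $z^2+c$, we have $m(t,x)=2^{-n}$ when $2^{-n}G(0)<t\le2^{1-n}G(0)$. Then $L_k/k\to G(0)/\log2$, and \eqref{formula} gives the value $\log2/(\log2+G(0))$ known from \cite{Pr}.

The formula also gives a sufficient condition for dimension one with no capacity density assumption. Let $N(t)$ be the number of components of $\{G<t\}$.

\begin{Corollary}
If $\displaystyle\int_0^{1/2}\frac{N(t)}{\log(1/t)}\,dt<\infty$, then $\dim_*\omega=\dim^*\omega=1$.
\end{Corollary}
\begin{proof}
We have $\int m(t,x)^{-1}d\omega(x)\le N(t)$. By Fubini's theorem, for almost every $x$ the function $1/(m(t,x)\log(1/t))$ is integrable on $(0,1/2)$. Dominated convergence gives $L_k(x)/k\to0$.
\end{proof}

When $G$ is continuous, $N(t)-1$ is the number of critical points $z$ with $G(z)\ge t$, counted with multiplicity. The hypothesis then holds as soon as $\sum G(z)/\log(2+1/G(z))$ converges, the sum being over the critical points. This is weaker than the Parreau--Widom condition $\sum G(z)<\infty$.

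We make no claim about $\ov d$ for sets that are not uniformly perfect, beyond the inequality $\ov d\ge(1+\liminf L_k/k)^{-1}$ obtained above. The method depends on Lemma \ref{wring} and is confined to the plane.

\end{document}
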